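\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\setlist[enumerate]{label=\textup{\textbf{(\roman*)}},itemsep=2pt}

\newcommand{\CC}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\sR}{\mathsf R}
\newcommand{\sF}{\mathsf F}
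\newcommand{\sD}{\mathsf D}
\newcommand{\bR}{\mathbf R}
\newcommand{\bF}{\mathbf F}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bM}{\mathbf M}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\bs}{\boldsymbol\sigma}
\newcommand{\e}{\mathrm e}
\renewcommand{\i}{\mathrm i}
\newcommand{\smin}{s_{\min}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Linear Growth of Entanglement in the Heisenberg Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract.}
We study the entanglement entropy between the two halves of the isotropic spin-$\frac12$ Heisenberg chain, prepared in a product of identical two-site states such as the N\'eel state or the dimer state. We prove that, unless the initial state is ferromagnetic, this entropy lies between two positive multiples of $t$ at all large times $t$, uniformly in the length of the chain. It follows that matrix product approximations of the evolved state need a bond dimension exponential in $t$. The proof uses neither Bethe eigenvectors nor replicas. From the Yang--Baxter and reflection equations, and with the help of Lieb--Robinson bounds, we construct of order $t$ weak measurements on one half of the chain that preserve its reduced state and obey an exclusion principle.}

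\tableofcontents

\section{Introduction}

A clean spin chain that starts in an unentangled state is expected to build up entanglement at a constant rate. This expectation was formulated by Calabrese and Cardy~\cite{CC05}, and it is the usual explanation of why tensor network simulations of real-time dynamics reach only short times. Write $S(t)$ for the entanglement entropy between the two halves of a long chain. Earlier work on $S(t)$ is of three kinds.

\begin{description}
\item[\textbf{(a) Upper bounds.}] For every bounded short-range interaction, $S(t)$ grows at most linearly~\cite{EO06,BHV06}.

\item[\textbf{(b) Lower bounds and exact solutions.}] Schuch, Wolf, Vollbrecht and Cirac~\cite{SWVC08} proved a linear lower bound for the transverse-field Ising chain, and the slope was computed for the XY chain in~\cite{FC08}. These chains are equivalent to free fermions. The exact results with interactions concern discrete time: dual-unitary circuits~\cite{BKP19,PBCP20}, the Rule~54 automaton~\cite{KB21}, and limiting cases of random circuits~\cite{NRVH17}. For generic local Hamiltonians and typical product states, \cite{LPC26} proves a volume law at most late times in a finite system, without a rate of growth.

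\item[\textbf{(c) Predictions for interacting integrable chains.}] For Heisenberg chains, linear growth was observed numerically in~\cite{DMCF06}. Alba and Calabrese~\cite{AC17,AC18} conjectured a formula for the slope, with the quench from the N\'eel state as a main example. The formula is supported by simulations and by arguments that exchange space and time~\cite{BKALC22,TCKB26}, but these arguments are not proofs.
\end{description}

To our knowledge it has remained open whether $S(t)$ grows linearly for the N\'eel quench in the Heisenberg chain. We prove that it does. The same holds for every product of identical two-site states, apart from the ferromagnetic ones, which are stationary. We do not determine the slope, so the formula of~\cite{AC17} remains a conjecture for this chain.

The proof bounds the entropy of one half of the chain from below by the amount of information that this half retains about a sequence of measurements. It has three ingredients.

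\begin{description}
\item[\textbf{(1) Weak detectors.}] Two auxiliary spins with complex conjugate spectral parameters $u\pm\i\eta$, $\eta<\frac12$, interact unitarily with the chain once their scalar product is suitably changed. For $\eta$ close to $\frac12$, their total spin ($0$ or $1$) rarely flips. Spectral parameters of this kind appear in the quasi-local charges of~\cite{IMP15}, which near $\eta=\frac12$ resolve the density of Bethe holes at rapidity $u$~\cite{IQNB16}. The point $\eta=\frac12$ is the fusion point of~\cite{KRS81}.

\item[\textbf{(2) Invariance.}] Two-site product states are related to solutions of the reflection equation~\cite{Skl88,GZ94,PPV17}. It follows that two detectors with rapidities $u$ and $-u$ can be prepared, with equal total spins, in a state that passes through the initial state without changing it. We use this pair as a probe of the reduced state at time $t$. The probe preserves that state, but for $t>0$ its two total spins may come out different. The errors due to the propagation of boundary terms are controlled by the Lieb--Robinson bound and Fannes' inequality. This combination is used for entanglement in~\cite{EO06} and for the conservation of entropy in~\cite{JPS26}.

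\item[\textbf{(3) Exclusion.}] Two successive probes with the same rapidity are very unlikely to come out unbalanced in the same way. This is a form of the sign in the Zamolodchikov exchange relation~\cite{ZZ79} at coinciding rapidities. The half chain therefore remembers each outcome to some extent, and there is room for of order $t$ probes that do not erase each other's traces.
\end{description}

Section~\ref{sec:setup} introduces the model and the standard estimates that we need. Section~\ref{sec:main} states the results and reduces them to the existence of the probes. The probes are constructed in Section~\ref{sec:proofs}.

\section{Setup}
\label{sec:setup}

All Hilbert spaces are finite-dimensional. A \emph{spin} is a copy of $\CC^2$. We write $\bs_a$ for the vector of Pauli matrices of the spin $a$, and $P_{ab}=\frac12(1+\bs_a\cdot\bs_b)$ for the flip of the spins $a$ and $b$. In an identity between operators or vectors, $O(x)$ stands for a term of norm at most $Cx$. The constants $c,C>0$ may change from line to line and depend only on the vector $\phi$ below.

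\subsection{The quench}

Let $N$ be even. The chain has sites $1,\dots,2N$ and halves $A=\{1,\dots,N\}$ and $B=\{N+1,\dots,2N\}$. Its Hamiltonian is
\[
H=\sum_{x=1}^{2N-1}P_{x,x+1}=H_A+P_{N,N+1}+H_B .
\]
Given a unit vector $\phi\in\CC^2\otimes\CC^2$, we set
\[
\psi=\phi^{\otimes N},\qquad \psi_{N,t}=\e^{-\i tH}\psi,\qquad
\rho_{N,t}=\tr_B|\psi_{N,t}\rangle\langle\psi_{N,t}|,\qquad S_N(t)=S(\rho_{N,t}),
\]
where $S$ is the von Neumann entropy. Note that $S_N(0)=0$. The N\'eel state corresponds to $\phi={\uparrow}\otimes{\downarrow}$, and the dimer state to the singlet. We call $\phi$ \emph{ferromagnetic} if it is of the form $\phi_1\otimes\phi_1$. In that case $\psi$ is an eigenvector of $H$ and $S_N(t)=0$ for all $t$.

\subsection{Singlets and triplets}

On $\cW=\CC^2\otimes\CC^2$, with spins $1,2$ and flip $P$, put $\bJ=\frac12(\bs_1+\bs_2)$ and $\bM=\frac12(\bs_1-\bs_2)$. Let $e_0=({\uparrow\downarrow}-{\downarrow\uparrow})/\sqrt2$ be the singlet. The vectors $e_\alpha=M_\alpha e_0$, $\alpha=1,2,3$, form an orthonormal basis of the triplet space, which we identify with $\CC^3$. One has $P\bM=-\bM P$ and
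\begin{equation}
\bJ e_0=0,\qquad J_\alpha e_\beta=\i\sum_\gamma\epsilon_{\alpha\beta\gamma}e_\gamma,\qquad
M_\alpha e_\beta=\delta_{\alpha\beta}e_0,\qquad \bs_1\times\bs_2=-2\i P\bM .
\label{eq:JM}
\end{equation}
We decompose
\[
\phi=\mu e_0+\bn\cdot\be=(\mu+\bn\cdot\bs_1)e_0,\qquad \mu\in\CC,\quad\bn\in\CC^3,
\]
where the dot product is bilinear. Then $\phi$ is ferromagnetic if and only if $\mu=0$ and $\bn\cdot\bn=0$.

The total spin on $\cW$, which is $0$ or $1$, will be called the \emph{label}. Its spectral projections are $\Pi_0$ and $\Pi_1$. On several copies of $\cW$, a string of labels defines a \emph{sector}, with projection $\Pi^{10}=\Pi_1\otimes\Pi_0$, and so on. For an operator $V$ on $\cW\otimes\cH$ we write $V_{ij}=\Pi_iV\Pi_j$ and identify the two label subspaces with $\cH$ and $\CC^3\otimes\cH$. If $V$ is unitary, then
\begin{equation}
\nu(V)\coloneqq\|[V,\Pi_1]\|=\|V_{10}\|=\|V_{01}\|,\qquad
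\smin(V_{00})^2=\smin(V_{11})^2=1-\nu(V)^2,
\label{eq:nu}
\end{equation}
where $\smin$ denotes the smallest singular value.

\subsection{Standard estimates}

We use the Lieb--Robinson bound~\cite{LR72,NSY19} in the following form. For every $\lambda>0$ there are absolute constants $C_\lambda,v_\lambda$ with this property. If $H'$ is a sum of some of the terms $P_{x,x+1}$, $X$ acts on one site or two adjacent sites, and $Y$ acts on sites at distance at least $r$ from those, then
\begin{equation}
\|[\e^{\i sH'}X\e^{-\i sH'},Y]\|\le C_\lambda\|X\|\|Y\|\,\e^{v_\lambda|s|-\lambda r}.
\label{eq:LR}
\end{equation}
Expanding in a basis shows that, up to a constant factor, the same bound holds when $X$ and $Y$ also act on two different auxiliary spaces of bounded dimension.

Fannes' inequality~\cite{Fan73,Aud07} states that density matrices in dimension $n$ with $\frac12\|\rho-\rho'\|_1=\varepsilon$ satisfy
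\begin{equation}
|S(\rho)-S(\rho')|\le\varepsilon\log n+h_2(\varepsilon),
\label{eq:Fannes}
\end{equation}
where $h_2$ is the binary entropy. For mutual information we need the chain rule, Pinsker's inequality $I(X{:}Y)\ge\frac12\|\omega_{XY}-\omega_X\otimes\omega_Y\|_1^2$, and the bound $I(X{:}Y)\le S(\omega_Y)$, valid when $X$ is classical; see~\cite{Wil17}.

An \emph{instrument} is a pair $(\Phi^0,\Phi^1)$ of completely positive maps whose sum $\Phi$ preserves the trace. A star denotes the dual map on observables. The \emph{effect} of the instrument is $E=\Phi^{1*}(1)$, so that the outcome $1$ has probability $\tr(\rho E)$ in the state $\rho$.

\section{Main results}
\label{sec:main}

\subsection{Linear growth}

\begin{theorem}\label{thm:main}
There is an absolute constant $\Gamma\ge1$ with the following property. For every $\phi$ that is not ferromagnetic there are $c>0$ and $t_0$ such that
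\[
ct\le S_N(t)\le\Gamma t
\]
for all $t\ge t_0$ and all even $N\ge\Gamma t$. The limit $\lim_{N\to\infty}S_N(t)$ exists and obeys the same bounds.
\end{theorem}

The new assertion is the lower bound. It covers every non-ferromagnetic product state of period two, in particular the N\'eel and tilted N\'eel states, as well as the dimer state. The sign of the coupling plays no role, since replacing $H$ by $-H$ amounts to replacing $\phi$ by its complex conjugate.

As in~\cite{SWVC08}, the entropy bound restricts approximations by matrix product states.

\begin{corollary}\label{cor:mps}
If $\phi$ is not ferromagnetic, there are $c,\varepsilon_0>0$ and $t_0$ such that, for $t\ge t_0$ and even $N\ge\Gamma t$, every vector within distance $\varepsilon_0$ of $\psi_{N,t}$ has Schmidt rank at least $\e^{ct}$ across the central bond.
\end{corollary}

Both statements are proved in Section~\ref{sec:probes}. The following consequence of the Lieb--Robinson bound, proved in Section~\ref{sec:lines}, reduces them to chains of length proportional to $t$.

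\begin{proposition}\label{prop:length}
If $N\ge\Gamma t$ is even and sufficiently large, then $\psi_{N+2,t}$ is within distance $\e^{-N}$ of a unit vector that has the same nonzero Schmidt coefficients as $\psi_{N,t}$.
\end{proposition}

\subsection{An entropy bound from exclusion}

The next theorem applies to any quantum system. Its hypothesis (ii) says that the outcome $1$ is unlikely to occur twice in a row, and (iii) says that a measurement whose outcome is ignored hardly affects the effects.

\begin{theorem}\label{thm:criterion}
Let $(\Phi_j^0,\Phi_j^1)$, $j=1,\dots,m$, be instruments with effects $E_j$. Let $\rho_0$ be a state and $\rho_j=\Phi_j(\rho_{j-1})$. Suppose that $p,q,\varepsilon>0$ satisfy $8\varepsilon q\le p^2$ and that, for every $j$,
\begin{enumerate}
\item $\|E_j\|\le q$ and $\tr(\rho_{j-1}E_j)\ge p$;
\item $\|\Phi_j^{1*}(E_j)\|\le\varepsilon q$;
\item $\|\Phi_j^*(E_j)-E_j\|\le\varepsilon$ and $\|\Phi_{j+1}^*\circ\dots\circ\Phi_m^*(E_j)-E_j\|\le\varepsilon$.
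\end{enumerate}
Then $S(\rho_m)\ge mp^4/(8q^2)$.
\end{theorem}

\begin{proof}
Apply the instruments in the order $1,\dots,m$. Let $\beta_1,\dots,\beta_m\in\{0,1\}$ be the outcomes and let $Y$ denote the quantum system at the end. Then
\[
S(\rho_m)\ge I(\beta_1\dots\beta_m{:}Y)=\sum_{j=1}^mI(\beta_j{:}Y\,|\,\beta_1\dots\beta_{j-1}).
\]
Fix $j$ and condition on $\beta_1,\dots,\beta_{j-1}$. Let $\varrho$ be the conditional state before step $j$ and $\pi=\tr(\varrho E_j)\le q$. Put $\tilde E=\Phi_{j+1}^*\circ\dots\circ\Phi_m^*(E_j)$. In the conditional joint state of $\beta_j$ and $Y$ we have $\langle\beta_j\rangle=\pi$ and, by (i)--(iii),
\[
\langle\beta_j\otimes E_j\rangle=\tr\bigl(\varrho\,\Phi_j^{1*}(\tilde E)\bigr)\le2\varepsilon q,\qquad
\langle E_j\rangle=\tr\bigl(\varrho\,\Phi_j^*(\tilde E)\bigr)\ge\pi-2\varepsilon .
\]
Hence $\gamma\coloneqq\langle\beta_j\rangle\langle E_j\rangle-\langle\beta_j\otimes E_j\rangle\ge\pi^2-4\varepsilon q$. The average of $\pi$ over $\beta_1,\dots,\beta_{j-1}$ is at least $p$, so that of $\gamma$ is at least $p^2/2$. By Pinsker's inequality the mutual information of the conditional state is at least $\gamma^2/(2q^2)$. Jensen's inequality now bounds each term of the sum from below by $p^4/(8q^2)$.
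\end{proof}

\subsection{Probes of the half chain}
\label{sec:probes}

Most of the work goes into the following statement, which is proved in Section~\ref{sec:proofprobes}.

\begin{theorem}\label{thm:probes}
Suppose that $\phi$ is not ferromagnetic. There are $c_1,\delta_0>0$ and $C_1\ge1$ such that the following holds for every $\delta\in(0,\delta_0]$ and all sufficiently large $t$, depending on $\delta$. Let $N$ be the smallest even integer with $N\ge\Gamma t$, and let $\rho=\rho_{N,t}$ and $m=\lfloor\sqrt\delta N\rfloor$. Then there are $m$ instruments on the half $A$ such that, for every $j$,
\begin{enumerate}
\item $\|E_j\|\le C_1\delta$ and $\tr(\rho E_j)\ge c_1\delta$;
\item $\|\Phi_j^{1*}(E_j)\|\le C_1\delta^{5/2}$;
\item $\|\Phi_j^*(E_j)-E_j\|\le C_1\delta^{5/4}$ and $\|\Phi_{j+1}^*\circ\dots\circ\Phi_m^*(E_j)-E_j\|\le C_1\delta^{5/4}$;
\item $\|\Phi_j(\rho)-\rho\|_1\le C_1\e^{-N}$.
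\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\delta\le\min\{\delta_0,1\}$ with $32C_1^2\delta^{1/4}\le c_1^2$, and first take $N$ as in Theorem~\ref{thm:probes}. With $\rho_0=\rho$, part (iv) gives $\|\rho_j-\rho\|_1\le C_1N\e^{-N}$ for all $j$. So for large $t$ Theorem~\ref{thm:criterion} applies with $p=c_1\delta/2$, $q=C_1\delta$ and $\varepsilon=C_1\delta^{5/4}$, and it yields $S(\rho_m)\ge cN$. By~\eqref{eq:Fannes}, $S_N(t)\ge cN-1$. Trivially $S_N(t)\le N\log2$.

By Proposition~\ref{prop:length} and~\eqref{eq:Fannes}, $|S_{N'+2}(t)-S_{N'}(t)|\le CN'\e^{-N'}$ for every even $N'\ge N$. Summing over $N'$ shows that the limit exists and extends both bounds to all longer chains.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mps}]
The distance of a vector from the vectors of Schmidt rank at most $\chi$ depends only on its Schmidt coefficients. By Proposition~\ref{prop:length} it is therefore enough to treat the smallest even $N\ge\Gamma t$, with $2\varepsilon_0$ in place of $\varepsilon_0$. If a vector of Schmidt rank $\chi$ is within $2\varepsilon_0$ of $\psi_{N,t}$, its normalization is within $4\varepsilon_0$, and~\eqref{eq:Fannes} gives $S_N(t)\le\log\chi+4\varepsilon_0N\log2+\log2$. For small $\varepsilon_0$ the claim follows from Theorem~\ref{thm:main}.
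\end{proof}

\section{Proofs}
\label{sec:proofs}

The matrix $R_{ab}(z)=z+\i P_{ab}$ satisfies $R(z)R(-z)=-(z^2+1)$ and the Yang--Baxter equation
\begin{equation}
R_{ab}(z_a-z_b)R_{ax}(z_a)R_{bx}(z_b)=R_{bx}(z_b)R_{ax}(z_a)R_{ab}(z_a-z_b).
\label{eq:YB}
\end{equation}

\subsection{Lines and locality}
\label{sec:lines}

\begin{definition}
A \emph{line} with auxiliary space $\cK$ is a pair $(L,L')$ of operators on $\cK\otimes\CC^2$, with $L$ invertible, such that
\begin{equation}
[P_{xy},L_yL_x]=-\i(L_y'L_x-L_yL_x')
\label{eq:Suth}
\end{equation}
for distinct sites $x,y$. We put $Q=-\i L^{-1}L'$ and $\tilde Q=LQL^{-1}$. The line is \emph{unitary} if $L$ is unitary and $Q$ is self-adjoint.
\end{definition}

Relation~\eqref{eq:Suth} is Sutherland's equation~\cite{Sut70}. In our examples $L$ depends on a spectral parameter and $L'$ is the derivative, so we write $L$ for the pair. The basic example is $R_{ax}(z)$, for which~\eqref{eq:Suth} follows from $[P_{xy},P_{ay}P_{ax}]=P_{ay}-P_{ax}$. One obtains new lines by multiplying with a nonvanishing scalar function of the parameter, by conjugating with a constant operator on $\cK$, and by taking a diagonal block of a block triangular line. The product $L^bL^a$ of two lines with different auxiliary spaces is also a line, with derivative $(L^b)'L^a+L^b(L^a)'$.

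Let $T=L_N\cdots L_1$. Multiplying~\eqref{eq:Suth} by the remaining factors and summing over the bonds of $A$, we get
\begin{equation}
(H_A-\tilde Q_N)\,T=T\,(H_A-Q_1).
\label{eq:intertw}
\end{equation}
For a time $t$ we define an operator on $\cK\otimes\cH_A$, where $\cH_A$ is the Hilbert space of $A$, by
\begin{equation}
V[L]=T\cM(t),\qquad \cM(s)=\e^{-\i s(H_A-Q_1)}\e^{\i sH_A}.
\label{eq:V}
\end{equation}
It is unitary if the line is. The construction respects intertwiners: for a linear map $\Sigma$ between auxiliary spaces,
\begin{equation}
\Sigma L=\hat L\Sigma\ \text{ and }\ \Sigma L'=\hat L'\Sigma\qquad\Longrightarrow\qquad\Sigma V[L]=V[\hat L]\Sigma .
\label{eq:natural}
\end{equation}
For all lines used below, $\dim\cK$, $\|L\|$, $\|L^{-1}\|$ and $\|L'\|$ are bounded by an absolute constant. The next lemma refers to such lines, and its proof fixes $\Gamma$.

\begin{lemma}\label{lem:loc}
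Let $N$ be sufficiently large and $0\le t\le N/\Gamma$.
\begin{enumerate}
\item $V[L^bL^a]=V[L^b]V[L^a]+O(\e^{-N})$.
\item $V[L]\e^{-\i tH}=\e^{-\i tH^L}T+O(\e^{-N})$, where
\[
H^L=H-P_{N,N+1}-\tilde Q_N+L_NP_{N,N+1}L_N^{-1}.
\]
\item Suppose that the line is unitary, that $K\in\cK$ is a unit vector, and that $K\otimes\phi$ is an eigenvector of $L_2L_1$. Then, with $\rho=\rho_{N,t}$,
\[
\bigl\|\tr_\cK\bigl(V[L]\,(|K\rangle\langle K|\otimes\rho)\,V[L]^*\bigr)-\rho\bigr\|_1\le C\e^{-N}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le s\le t\le N$, all operators below have norm at most $\e^{C_0N}$ with an absolute $C_0$. The function $\cM$ solves $\partial_s\cM=\i\cM\,\e^{-\i sH_A}Q_1\e^{\i sH_A}$. Take $\lambda$ in~\eqref{eq:LR} large compared with $C_0$, and $\Gamma\ge\max\{1,v_\lambda\}$. By Duhamel's formula, two kinds of quantities are then $O(\e^{-N})$, even after multiplication by any bounded number of factors $\e^{C_0N}$ that occur below. The first is the commutator of $\cM(s)$ with a bounded operator on the site $N$ and another auxiliary space. The second is the difference between $\cM(s)$ and $\e^{-\i s(H-Q_1)}\e^{\i sH}$.

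\smallskip\noindent\textbf{(i)} By~\eqref{eq:intertw}, $V(s)=T\cM(s)$ solves $\partial_sV=-\i[H_A,V]+\i\tilde Q_NV$. For the product line, $\tilde Q=\tilde Q^b+L^b\tilde Q^a(L^b)^{-1}$. Moreover,
\[
V^b\tilde Q_N^a=L_N^b\tilde Q_N^a(L_N^b)^{-1}V^b+T^b[\cM^b,\tilde Q_N^a].
\]
Thus $V^bV^a$ solves the equation of the product line up to the error $\i T^b[\cM^b,\tilde Q^a_N]V^a$, with the same initial value. Duhamel's formula gives (i).

\smallskip\noindent\textbf{(ii)} We have $V[L]\e^{-\i tH}=T\e^{-\i t(H-Q_1)}+O(\e^{-N})$, and $T(H-Q_1)T^{-1}=H^L$ by~\eqref{eq:intertw}.

\smallskip\noindent\textbf{(iii)} Let $T_B=L_{2N}\cdots L_{N+1}$. Then $T_BT(K\otimes\psi)=\tau K\otimes\psi$ with $|\tau|=1$. Relation~\eqref{eq:intertw} for the whole chain gives
\[
V[L](K\otimes\psi_{N,t})=T\e^{-\i t(H-Q_1)}(K\otimes\psi)+O(\e^{-N})
=\tau\,T_B^{-1}\e^{-\i t(H-\tilde Q_{2N})}(K\otimes\psi)+O(\e^{-N}).
\]
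As at the left end, $\e^{-\i t(H-\tilde Q_{2N})}=\cM_B\,\e^{-\i tH}+O(\e^{-N})$ with the unitary $\cM_B=\e^{-\i t(H_B-\tilde Q_{2N})}\e^{\i tH_B}$. Since $T_B^{-1}\cM_B$ does not act on $A$, it does not change the reduced state of $A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:length}]
Regard the chain of length $2N$ as the middle part of the chain of length $2N+4$, whose Hamiltonian we call $H^+$. Let $X$ be the sum of the two bonds that attach the outer pairs of sites. The unitary $Y(s)=\e^{-\i sH^+}\e^{\i s(H^+-X)}$ solves $\partial_sY=-\i\,\e^{-\i sH^+}X\e^{\i sH^+}Y$. By~\eqref{eq:LR}, with $\lambda$ and $\Gamma$ as above, removing the central bond from $H^+$ in this equation changes $Y(t)$ by at most $\e^{-N}$. After the removal the solution is a product of unitaries on the two halves. Finally, $\psi_{N+2,t}=Y(t)(\phi'\otimes\psi_{N,t}\otimes\phi')$ with $\phi'=\e^{-\i tP}\phi$.
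\end{proof}

\subsection{A unitary line with two labels}

Let $\frac14\le\eta<\frac12$ and put
\[
\theta=\sqrt{\tfrac14-\eta^2},\qquad G=(1-2\eta P)^{1/2}\ \text{ on }\cW,\qquad
g=\sqrt{\frac{1-2\eta}{1+2\eta}}\le2\theta .
\]
From now on $\theta$ is small, and all constants are uniform in $\theta$. Define on $\cW\otimes\CC^2$
\[
\Lambda_x(u)=G\,R_{2x}(u-\i\eta)R_{1x}(u+\i\eta)\,G^{-1}.
\]
With $\zeta=u+\frac\i2$, relations~\eqref{eq:JM} show that the product of the two $R$-matrices equals
$\zeta^2-\theta^2+\Pi_0+(\i\zeta\bJ+(\eta+\frac12P)\bM)\cdot\bs_x$. Since $\bM$ anticommutes with $P$, conjugation by $G$ replaces $\eta+\frac12P$ by $\theta P$. Hence
\begin{equation}
\Lambda_x(u)=\zeta^2-\theta^2+\Pi_0+(\i\zeta\bJ+\theta P\bM)\cdot\bs_x .
\label{eq:Lambda}
\end{equation}

Let $X_x(\omega)$ be either $R_{ax}(\omega)$ or $\Lambda_x(\omega)$. Let $w$ be real and $\omega=w+\i\eta$, and let $G$ act on two further spins $3,4$. Equation~\eqref{eq:YB} gives
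\begin{equation}
G^2X_3(\bar\omega)X_4(\omega)=X_3(\omega)X_4(\bar\omega)\,G^2 .
\label{eq:G2}
\end{equation}
Suppose that $X(\bar\omega)^*X(\omega)=\kappa(\omega)$ for a real polynomial $\kappa$. Then it follows from~\eqref{eq:G2} that $GX_3(\bar\omega)X_4(\omega)G^{-1}$ is $|\kappa(\omega)|$ times a unitary. For $X=R$ we have $\kappa(\omega)=\omega^2+1$, and we conclude that
\[
\Lambda(\bar u)^*\Lambda(u)=d(u)\coloneqq\bigl((u+\i\eta)^2+1\bigr)\bigl((u-\i\eta)^2+1\bigr),
\]
first for real $u$ and then for all $u$. So for real $u$,
\[
W(u)=d(u)^{-1/2}\Lambda(u)
\]
is a unitary line.

\subsubsection{Crossing two lines}

Let $a$ and $b$ be two copies of $\cW$, with spins $1,2$ and $3,4$, and let $\sF$ be their flip. With $\Lambda$ acting on $a$, set
\[
\tilde\sR_{ab}(w)=G_b\,\Lambda_3(w-\i\eta)\Lambda_4(w+\i\eta)\,G_b^{-1}.
\]
By the preceding argument with $X=\Lambda$, for real $w\neq0$ this is $|d(w+\i\eta)|$ times a unitary. We normalize it to the unitary
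\[
\sR_{ab}(w)=\frac{|\varsigma(w)|}{\varsigma(w)\,|d(w+\i\eta)|}\,\tilde\sR_{ab}(w),\qquad\varsigma(w)=w(w+2\i)(w^2+1).
\]
Four applications of~\eqref{eq:YB} give
\begin{equation}
\sR_{ab}(u-u')\,W^a(u)W^b(u')=W^b(u')W^a(u)\,\sR_{ab}(u-u').
\label{eq:RWW}
\end{equation}

\begin{lemma}\label{lem:cross}
For $\theta^2\le|w|\le1$, the operator $\sR(w)$ commutes with the sum of the two labels up to $O(\theta)$, and
\[
\sR(w)=\sR^0(w)+O\bigl(\theta+\theta^2/|w|\bigr).
\]
Here $\sR^0(w)$ commutes with both labels. It is the identity in the sectors $00$, $01$ and $10$, and it equals $-\sF+O(|w|)$ in the sector $11$.
\end{lemma}

\begin{proof}
By~\eqref{eq:G2} we also have $\tilde\sR(w)=G_b^{-1}\Lambda_3(w+\i\eta)\Lambda_4(w-\i\eta)G_b$. Of the two blocks that change the label of $b$, each of the two expressions for $\tilde\sR$ shows that one carries a factor $g$. By~\eqref{eq:Lambda}, the coefficients of the polynomial $\tilde\sR(w)$ therefore differ by $O(\theta)$ from those of $\tilde\sR^0(w)$, which we define as the label-preserving part of $\Lambda_3(w-\frac\i2)\Lambda_4(w+\frac\i2)$ at $\theta=0$.

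If $a$ has label $0$, then~\eqref{eq:Lambda} gives $\tilde\sR^0=(w^2+1)((w+\i)^2+1)=\varsigma(w)$. If $a$ has label $1$, then $\tilde\sR^0$ is the compression of
\[
w(w+\i)\,(w+\i\bJ_a\cdot\bs_3)(w+\i+\i\bJ_a\cdot\bs_4)
\]
to the singlet or triplet space of $b$. On the singlet this is $w(w+\i)(w^2+\i w+2)=\varsigma(w)$. On the triplet, $\sigma_3^\alpha\sigma_4^\beta$ compresses to $J_b^\alpha J_b^\beta+J_b^\beta J_b^\alpha-\delta_{\alpha\beta}$. So with $j=\bJ_a\cdot\bJ_b$, the product of the last two factors at $w=0$ compresses to $-2(j^2+j-1)=-2\sF$. Thus $\sR^0=\tilde\sR^0/\varsigma$ has the stated form, and $\tilde\sR^0(0)=0$.

From $R(0)=\i P$ and $R(2\i\eta)R(-2\i\eta)=-4\theta^2$ we get $\tilde\sR(0)=4\theta^2\sF$. Consequently
\[
\tilde\sR(w)=\varsigma(w)\sR^0(w)+4\theta^2\sF+O(\theta|w|).
\]
The first two terms commute with the sum of the labels. It remains to note that
\[
\frac{|d(w+\i\eta)|^2}{|\varsigma(w)|^2}=1+\frac{16\theta^4-8\theta^2w^2}{w^2(w^2+4)}
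\]
is bounded away from zero and equals $1+O(\theta^2+\theta^4/w^2)$.
\end{proof}

\subsubsection{Label flips}

For $\alpha=1,2,3$ define on $\cW$
\begin{equation}
Z_\alpha=g\,G\sigma_1^\alpha G^{-1}=|e_0\rangle\langle e_\alpha|+gJ_\alpha+g^2|e_\alpha\rangle\langle e_0| .
\label{eq:Z}
\end{equation}
We shall consider unitaries $V$ on $\cW\otimes\cH$ that satisfy
\begin{equation}
V^*Z_\alpha V=\sum_\beta Z_\beta\otimes D_{\alpha\beta}+1\otimes F_\alpha
\label{eq:VZV}
\end{equation}
for some operators $D_{\alpha\beta},F_\alpha$ on $\cH$. We regard $D$ as an operator on $\CC^3\otimes\cH$. If~\eqref{eq:VZV} holds for $V_1$ and $V_2$, acting on the same $\cW$ but on different spaces $\cH$, then it holds for $V_2V_1$ with $D=D_2D_1$. It holds for $V=\sR_{ab}(w)$, with $\cH$ the copy $b$. Indeed, this operator is a multiple of $(R_{23}R_{24})(R_{13}R_{14})$ conjugated by $G\otimes G$, and the first bracket commutes with $\bs_1$.

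\begin{lemma}\label{lem:flip}
Suppose that a unitary $V$ satisfies~\eqref{eq:VZV} up to $O(\theta^2)$, and let $\nu=\nu(V)$. Then
\begin{enumerate}
\item $\smin(D)\ge1-C(\nu^2+\theta^2)$;
\item $\nu^2\le1-\smin(D)^2+C\theta$;
\item $1-D^*D=V_{01}^*V_{01}+1\otimes V_{10}^*V_{10}+O(\nu^4+\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Insert~\eqref{eq:Z} into~\eqref{eq:VZV}. The blocks $01$, $00$ and $11$ give, in this order,
\begin{gather}
D=(1\otimes V_{00}^*)V_{11}+O(\theta\nu+\theta^2),\label{eq:D}\\
F_\alpha=V_{00}^*\langle e_\alpha|V_{10}+O(\theta),\qquad
1\otimes F_\alpha=V_{01}^*\langle e_\alpha|V_{11}+O(\theta).\label{eq:F}
\end{gather}
Part (i) follows from~\eqref{eq:D} and~\eqref{eq:nu}. By~\eqref{eq:D} and unitarity,
\[
1-D^*D=V_{01}^*V_{01}+V_{11}^*(1\otimes V_{01}V_{01}^*)V_{11}+O(\theta).
\]
The second term is nonnegative, which gives (ii). By the second relation in~\eqref{eq:F}, this term is $1\otimes\sum_\alpha F_\alpha^*F_\alpha+O(\theta)$. By the first, $\sum_\alpha F_\alpha^*F_\alpha=V_{10}^*V_{10}+O(\nu^4+\theta)$. This proves (iii).
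\end{proof}

\subsection{Dark vectors}

A \emph{configuration} is a sequence of spins $a_1,\dots,a_r$ with parameters $z_1,\dots,z_r$. We associate with it the operator $R_{a_rx}(z_r)\cdots R_{a_1x}(z_1)$. If $a$ directly follows $b$, then by~\eqref{eq:YB} the \emph{exchange} $R_{ab}(z_a-z_b)$ intertwines this operator with that of the configuration in which $a$ and $b$ are interchanged. For two configurations $\mathbf a,\mathbf b$, let $\cR_{\mathbf{ab}}$ be the product of exchanges that carries $(\mathbf b,\mathbf a)$ to $(\mathbf a,\mathbf b)$. Again by~\eqref{eq:YB}, an exchange inside $\mathbf a$ or inside $\mathbf b$ can be performed before or after it, with the same result.

Put
\[
k(z)=\mu e_0+(1-2\i z)\,\bn\cdot\be,\qquad\text{so that}\quad k(0)=\phi .
\]
The \emph{elementary vector} of a configuration $(a,b)$ with parameters $(z,-z)$ is $k_{ba}(z)$, where $b$ is the first tensor factor. We call a vector \emph{dark} if it is obtained by exchanges from a tensor product of elementary vectors. The next lemma is a version of the reflection equation for two-site states~\cite{Skl88,PPV17}, which we verify directly.

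\begin{lemma}\label{lem:dark}
If $K$ and $K'$ are dark vectors of $\mathbf a$ and $\mathbf b$, then $\cR_{\mathbf{ab}}(K\otimes K')$ is a multiple of $K\otimes K'$.
\end{lemma}

\begin{proof}
It suffices to treat two elementary vectors. Let $\mathbf a=(a,b)$ have parameters $(z,-z)$ and $\mathbf b=(2,1)$ have parameters $(\xi,-\xi)$. Then
\[
\cR_{\mathbf{ab}}=R_{b2}(-z-\xi)R_{b1}(\xi-z)\,R_{a2}(z-\xi)R_{a1}(z+\xi).
\]
Since $R(-z)R(z)$ is a scalar, it is enough to show that $k_{ba}(z)\otimes k_{12}(\xi)$ is annihilated by
\[
R_{a2}(z-\xi)R_{a1}(z+\xi)-R_{b1}(z-\xi)R_{b2}(z+\xi)
=(1-2\i z)\,\bM_{ba}\cdot\bJ_{12}+\bJ_{ba}\cdot(P_{12}-2\i\xi)\bM_{12}.
\]
This identity follows by expanding in Pauli matrices and using~\eqref{eq:JM}. Since $\bn\cdot\bJ$ annihilates $\bn\cdot\be$, the two terms on the right produce $\mu(1-2\i z)(1-2\i\xi)$ times
\[
\sum_\alpha e_\alpha\otimes J_\alpha(\bn\cdot\be)\qquad\text{and}\qquad\sum_\alpha J_\alpha(\bn\cdot\be)\otimes e_\alpha ,
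\]
respectively. These vectors are opposite, by the antisymmetry of $\epsilon_{\alpha\beta\gamma}$.
\end{proof}

Let $u$ be real and $z=u+\i\eta$. Up to a scalar and conjugation by $G\otimes G$, the product $W^b(-u)W^a(u)$ is the operator of the configuration $(1,2,3,4)$ with parameters $(z,\bar z,-\bar z,-z)$. We reach this configuration from $(2,3,1,4)$ by the exchanges $R_{13}(2u)$ and $R_{12}(2\i\eta)$. Hence $R_{12}(2\i\eta)\chi$ is dark, where
\[
\chi=R_{13}(2u)\,k_{32}(\bar z)k_{41}(z)=2u\,k_{32}(\bar z)k_{41}(z)+\i\,k_{12}(\bar z)k_{43}(z).
\]
Evaluating in each sector, we find that $(G\otimes G)R_{12}(2\i\eta)\chi$ is $\i(1-4\eta^2)$ times
\begin{equation}
\Pi^{11}\chi-\Pi^{00}\chi+g^{-1}\Pi^{10}\chi-g\,\Pi^{01}\chi .
\label{eq:K}
\end{equation}
We denote by $K(u)\in\cW\otimes\cW$ the normalization of this vector.

\begin{lemma}\label{lem:K}
If $\phi$ is not ferromagnetic, there is a compact interval $I\subset[\frac14,\frac13]$ of positive length such that, for $u\in I$ and small $\theta$,
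\[
\|\Pi^{00}K\|\ge c,\qquad\|\Pi^{11}K\|\ge c,\qquad\|\Pi^{10}K\|+\|\Pi^{01}K\|\le C\theta,\qquad\|\partial_uK\|\le C .
\]
\end{lemma}

\begin{proof}
Put $f_\pm=1\pm2\eta-2\i u$. We pair $\chi$ with the singlet $(e_0)_{43}$, using $\bs_1e_0=-\bs_2e_0$ and the fact that $(e_0)_{41}(e_0)_{32}$ pairs to $\frac12(e_0)_{12}$. The result is
\begin{multline*}
(\mu+f_-\bn\cdot\bs_1)\bigl((u+\i)\mu-uf_+\bn\cdot\bs_1\bigr)e_0\\
=\bigl((u+\i)\mu^2-uf_+f_-\,\bn\cdot\bn\bigr)e_0+(1-2\eta)(2u+\i)\,\mu\,\bn\cdot\be .
\end{multline*}
So $g^{-1}\Pi^{10}\chi$ and its derivative in $u$ are $O(\theta)$. At $\eta=\frac12$ we have $f_+f_-=-4u(u+\i)$, and the coefficient of $e_0$ becomes $(u+\i)(\mu^2+4u^2\,\bn\cdot\bn)$. As $\phi$ is not ferromagnetic, it has at most one positive zero. We choose $I$ to avoid that zero.

It remains to see that $\Pi^{11}\chi\ne0$ at $\eta=\frac12$. The totally symmetric part of $\chi$ lies in the sector $11$ and equals $(2u+\i)f_+f_-$ times that of $(\bn\cdot\be)\otimes(\bn\cdot\be)$. It is nonzero if $\bn\ne0$. If $\bn=0$, then $\Pi^{11}\chi=2u\mu^2\,\Pi^{11}(e_0)_{32}(e_0)_{41}\ne0$. The lemma now follows from~\eqref{eq:K} by continuity and compactness.
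\end{proof}

\begin{remark}
For the N\'eel state, $\|\Pi^{11}K\|^2/\|\Pi^{00}K\|^2$ tends to $u^2(19+12u^2)/((1+u^2)(1+4u^2))$ as $\theta\to0$. This is the ratio of hole to particle densities for unbound magnons found in~\cite{BWF14} by the Bethe ansatz. So the label of a detector can be read as the occupation of a quasiparticle mode. We do not use this interpretation.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:probes}}
\label{sec:proofprobes}

Let $\delta>0$ be small and choose $\eta$ so that
\[
\theta^2=\delta/N .
\]
We take $N$ so large that $\theta\le\delta^2$ and $N\e^{-N}\le\theta^2$. The constants $c,C$ do not depend on $\delta$ or $N$. Up to and including Lemma~\ref{lem:balance}, $t$ may be any time in $[0,N/\Gamma]$.

\subsubsection{The probes}

For $\frac14\le|u|\le\frac13$ put $V(u)=V[W(u)]$. By~\eqref{eq:V} and~\eqref{eq:Lambda},
\begin{equation}
\|V(u)-V(u')\|\le CN|u-u'| .
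\label{eq:Lip}
\end{equation}
Relations~\eqref{eq:RWW} and~\eqref{eq:natural}, together with Lemma~\ref{lem:loc}(i), give
\begin{equation}
\sR_{ab}(u-u')\,V^a(u)V^b(u')=V^b(u')V^a(u)\,\sR_{ab}(u-u')+O(\e^{-N}).
\label{eq:RVV}
\end{equation}

Let $\mathsf p$ be the projection of $\CC^3\otimes\CC^2$ onto total spin $\frac12$. With $z=w+\frac\i2$, define
\begin{equation}
\sD(z)=\frac{z(z+\i\bJ\cdot\bs)}{z^2+1}
=\frac{w+\i/2}{w-\i/2}\left(1-\mathsf p+\frac{w-3\i/2}{w+3\i/2}\,\mathsf p\right).
\label{eq:sD}
\end{equation}
This operator is unitary for real $w$. The value $z=u+\i\eta$ corresponds to $w=u-\i\vartheta$, where $\vartheta=\frac12-\eta\in[\theta^2,2\theta^2]$.

\begin{lemma}\label{lem:weak}
The operator $\sD$ is a line. The unitary $V(u)$ satisfies~\eqref{eq:VZV} up to $O(\theta^2)$, with $D=D(u)\coloneqq V[\sD(u+\i\eta)]$. Moreover, $\nu(V(u))^2\le C\delta$.
\end{lemma}

\begin{proof}
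One has $R_{1x}(z)^{-1}\bs_1R_{1x}(z)=(z^2\bs_1+z\,\bs_1\times\bs_x+\bs_x)/(z^2+1)$. With $z=u+\i\eta$ and $Z_0=1$, it follows that
\[
W^{-1}Z_rW=\sum_{r'=0}^3X_{rr'}Z_{r'},\qquad r=0,\dots,3 .
\]
Here the $X_{rr'}$ act on the site, $X_{00}=1$, $X_{0\alpha}=0$, $X_{\alpha0}=g\sigma^\alpha/(z^2+1)$, and $(X_{\alpha\beta})=\sD(z)$.

Let $\partial_x$ denote differentiation in the spectral parameter of the factors at the site $x$. Relation~\eqref{eq:Suth} says that the derivation $[P_{xy},\,\cdot\,]+\i(\partial_y-\partial_x)$ annihilates $W_yW_x$. It therefore annihilates $(W_yW_x)^{-1}Z_rW_yW_x=\sum_{r'}(X_yX_x)_{rr'}Z_{r'}$. The $Z_r$ are linearly independent, so $X$ is a line, and so is its diagonal block $\sD$.

The map $\Sigma=\sum_r|r\rangle\otimes Z_r$ satisfies $\Sigma W=WX\Sigma$ for all $u$. By~\eqref{eq:natural} and Lemma~\ref{lem:loc}(i),
\[
V(u)^*Z_rV(u)=\sum_{r'}Z_{r'}\otimes V[X]_{rr'}+O(\e^{-N}).
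\]
Like $X$, the operator $V[X]$ is block triangular, and its $3\times3$ block is $V[\sD]$. This is~\eqref{eq:VZV}.

Finally, by~\eqref{eq:sD} the line $\sD(u+\i\eta)$ satisfies $\|\sD^{-1}\|\le1+C\theta^2$ and $\|Q-Q^*\|\le C\theta^2$. Hence $\|D(u)^{-1}\|\le\e^{C\theta^2N}=\e^{C\delta}$, and Lemma~\ref{lem:flip}(ii) gives the last assertion.
\end{proof}

A \emph{probe} with rapidity $u\in I$ consists of two copies $a,b$ of $\cW$, prepared in the state $K(u)$ and coupled to the half chain by
\[
U(u)=V^b(-u)V^a(u).
\]
We write $\cI_u$ for the isometry $\varphi\mapsto U(u)(K(u)\otimes\varphi)$ from $\cH_A$ to $\cW\otimes\cW\otimes\cH_A$. The probe is \emph{broken} in the sectors $10$ and $01$. Lemmas~\ref{lem:K} and~\ref{lem:weak} give
\begin{equation}
\|\Pi^{10}\cI_u\|+\|\Pi^{01}\cI_u\|\le C\sqrt\delta .
\label{eq:small}
\end{equation}
Given $\Pi\in\{\Pi^{10},\Pi^{01}\}$, we define an instrument by
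\begin{equation}
\Phi(\varrho)=\tr_{\cW\otimes\cW}(\cI_u\varrho\,\cI_u^*),\qquad
\Phi^1(\varrho)=\tr_{\cW\otimes\cW}(\Pi\cI_u\varrho\,\cI_u^*\Pi),\qquad \Phi^0=\Phi-\Phi^1 .
\label{eq:instr}
\end{equation}
Its effect is $E=\cI_u^*\Pi\cI_u$, and $\|E\|\le C\delta$ by~\eqref{eq:small}.

The $m$ instruments of the theorem are of this form. Their rapidities $u_1,\dots,u_m$ are equally spaced in the left half of $I$, with spacing $|I|/(2m)$. The projection $\Pi$ will be chosen for each $j$ in Section~\ref{sec:break}. All other estimates hold for both choices.

Apply Lemma~\ref{lem:dark} with $\mathbf b$ consisting of the sites $(2,1)$, with zero parameters and dark vector $\phi$. It shows that
\begin{equation}
K(u)\otimes\phi\ \text{ is an eigenvector of }\ L_2L_1,\qquad L=W^b(-u)W^a(u).
\label{eq:eigen}
\end{equation}
Since $U(u)=V[L]+O(\e^{-N})$, Lemma~\ref{lem:loc}(iii) proves Part (iv) of the theorem.

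\subsubsection{Proof of Part (i)}
\label{sec:break}

We must show that a probe is broken with probability at least $c\delta$. The idea is that the two lines of an unbroken probe flip at the same rate, whereas the time evolution changes the rates at $u$ and $-u$ in opposite directions.

Fix $u\in I$. Write $K=K(u)$, $U=U(u)$, $V^a=V(u)$, $V^b=V(-u)$, $D^a=D(u)$ and $D^b=D(-u)$. Let $\sR=\sR_{ba}(-2u)$. By Lemma~\ref{lem:cross} it commutes with both labels up to $O(\theta)$, and by~\eqref{eq:RVV}
\begin{equation}
\sR\,V^bV^a=V^aV^b\,\sR+O(\e^{-N}).
\label{eq:swap}
\end{equation}
Let $\kappa^a$ and $\kappa^b$ be the normalizations of $\Pi^{11}K$ and $\Pi^{11}\sR K$. For a unit vector $\varphi$ of the whole chain, set
\[
\ell_i=\|D^i(\kappa^i\otimes\varphi)\|^2\quad(i=a,b),\qquad
\beta=\|\Pi^{10}U(K\otimes\varphi)\|+\|\Pi^{01}U(K\otimes\varphi)\| .
\]

\begin{lemma}\label{lem:balance}
One has $\ell_i=1-O(\delta)$ and $|\ell_a-\ell_b|\le C(\sqrt\delta\,\beta+\delta^2)$.
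\end{lemma}

\begin{proof}
Put $p_0=\|\Pi^{00}K\|^2$, $p_1=\|\Pi^{11}K\|^2$, and
\[
x_i=\|V^i_{10}\varphi\|^2,\qquad y_i=\|V^i_{01}(\kappa^i\otimes\varphi)\|^2 .
\]
By Lemma~\ref{lem:weak}, $x_i$ and $y_i$ are $O(\delta)$. By Lemma~\ref{lem:flip}(iii),
\begin{equation}
1-\ell_i=x_i+y_i+O(\delta^2).
\label{eq:ell}
\end{equation}

Up to $O(\theta)$, the vector $\Pi^{10}U(K\otimes\varphi)$ is the sum of the contributions of $\Pi^{00}K$ and $\Pi^{11}K$. The first is $V^b_{00}V^a_{10}(\Pi^{00}K\otimes\varphi)$. By~\eqref{eq:nu} its norm is $\sqrt{p_0x_a}+O(\delta^{3/2})$. By~\eqref{eq:swap}, the second has the same norm as $V^a_{11}V^b_{01}(\Pi^{11}\sR K\otimes\varphi)$ up to $O(\theta)$, and this norm is $\sqrt{p_1y_b}+O(\delta^{3/2})$. Therefore $|\sqrt{p_0x_a}-\sqrt{p_1y_b}|\le\beta+C\delta^{3/2}$. The sector $01$ gives the same inequality with $a$ and $b$ interchanged. With $r=\sqrt\delta\,\beta+\delta^2$, we obtain $p_0x_a-p_1y_b=O(r)$ and $p_0x_b-p_1y_a=O(r)$, and hence
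\begin{equation}
p_0(x_a-x_b)+p_1(y_a-y_b)=O(r).
\label{eq:plus}
\end{equation}

Next, the probability that the line $a$ has label $1$ in $U(K\otimes\varphi)$ is not affected by $V^b$. The two main components of $K$ are distinguished by the label of $b$, so this probability is $p_0x_a+p_1(1-y_a)+O(\theta)$. By~\eqref{eq:swap}, the corresponding probability for $b$ is $p_0x_b+p_1(1-y_b)+O(\theta)$. The two probabilities differ by at most $\beta^2$, and $\beta^2\le C\sqrt\delta\,\beta$ by~\eqref{eq:small}. Thus
\begin{equation}
p_0(x_a-x_b)-p_1(y_a-y_b)=O(r).
\label{eq:minus}
\end{equation}
Since $p_0,p_1\ge c$, the lemma follows from~\eqref{eq:ell}, \eqref{eq:plus} and~\eqref{eq:minus}.
\end{proof}

From now on $t$ and $N$ are related as in the theorem. Let $\ell_i(t)$ and $\beta(t)$ be the above quantities for $\varphi=\psi_{N,t}$. Let $\ell_i(0)$ and $\beta(0)$ be those for $\varphi=\psi$ and time $0$ in~\eqref{eq:V}, with the same $N$ and $\theta$. At time $0$, relation~\eqref{eq:eigen} shows that $U(K\otimes\psi)$ is a multiple of $K\otimes\psi$. So $\beta(0)=O(\theta)$, and Lemma~\ref{lem:balance} gives
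\begin{equation}
|\ell_a(0)-\ell_b(0)|\le C\delta^2 .
\label{eq:time0}
\end{equation}

By Lemma~\ref{lem:loc}(ii),
\begin{equation}
\ell_i(t)=\|\e^{-\i tH^{\sD}}T(\kappa^i\otimes\psi)\|^2+O(\e^{-N}),\qquad\ell_i(0)=\|T(\kappa^i\otimes\psi)\|^2,
\label{eq:ellt}
\end{equation}
where $T$ and $H^\sD$ belong to the line $\sD$, at $w=u-\i\vartheta$ for $i=a$ and at $w=-u-\i\vartheta$ for $i=b$. For this line,
\[
Q=\tilde Q=-\frac1{w^2+\frac14}+\frac{3\,\mathsf p}{w^2+\frac94}.
\]
Hence $H^\sD$ is holomorphic in $w$ near the real axis, self-adjoint for real $w$, and
\[
\partial_wH^\sD=-\frac{2w}{(w^2+\frac14)^2}+\frac{6w\,\mathsf p_N}{(w^2+\frac94)^2}
+\frac{3\i}{w^2+\frac94}\,\sD_N[\mathsf p_N,P_{N,N+1}]\sD_N^{-1}.
\]
For $\frac14\le|w|\le\frac13$ the first term is a scalar of modulus at least $5$. The second has norm at most $\frac25$. The third has norm at most $\frac43$, because $\|[\mathsf p,P]\|\le1$. We arrive at the operator inequalities
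\[
\partial_wH^\sD\le-3\quad\text{at }w=u,\qquad\partial_wH^\sD\ge3\quad\text{at }w=-u .
\]
At $w=\pm u-\i\vartheta$, the imaginary part of $H^\sD$ is $-\vartheta\,\partial_wH^\sD|_{w=\pm u}+O(\theta^4)$. So the squared norm in~\eqref{eq:ellt} grows at an exponential rate of at least $5\theta^2$ for $i=a$, and it does not grow for $i=b$. Using $\ell_a(0)\ge\frac12$ and~\eqref{eq:time0}, we get
\[
\ell_a(t)-\ell_b(t)\ge2\theta^2t-C\delta^2\ge\delta/\Gamma-C\delta^2 .
\]
For small $\delta$, Lemma~\ref{lem:balance} now forces $\beta(t)\ge c\sqrt\delta$. Hence, for each $j$, at least one of the two choices of $\Pi$ in~\eqref{eq:instr} gives $\tr(\rho E_j)\ge c\delta$. We make that choice, and Part (i) is proved.

\subsubsection{Proof of Part (ii)}

We treat $\Pi=\Pi^{10}$; the other case is the same with the roles of the labels of $a$ and $b$ interchanged. Let $u=u_j$ and
\[
u'=u+h,\qquad h=\delta^{3/4}/N .
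\]
The offset is chosen so that $h\le\theta$ and $\theta^2/h=\delta^{1/4}$, while~\eqref{eq:Lip} and Lemma~\ref{lem:K} give
\begin{equation}
\|\cI_{u'}-\cI_u\|\le C\delta^{3/4}.
\label{eq:close}
\end{equation}
Consider a probe $(a,b)$ with rapidity $u$ and a probe $(a',b')$ with rapidity $u'$, and list labels in the order $a,b,a',b'$. Sending the probes in the two possible orders defines two isometries on $\cH_A$,
\[
Y=U(u')U(u)\bigl(K(u)\otimes K(u')\otimes\,\cdot\,\bigr),\qquad
\tilde Y=U(u)U(u')\bigl(K(u)\otimes K(u')\otimes\,\cdot\,\bigr).
\]
By~\eqref{eq:small}, their components in a sector with $n$ broken probes have norm at most $C\delta^{n/2}$. Put
\[
\bR=\sR_{b'a}(-u-u')\,\sR_{a'a}(h)\,\sR_{b'b}(-h)\,\sR_{a'b}(u+u').
\]
By Lemma~\ref{lem:dark}, $K(u)\otimes K(u')$ is an eigenvector of this unitary, with some eigenvalue $\tau$. Hence~\eqref{eq:RVV} gives
\begin{equation}
\bR Y=\tau\tilde Y+O(\e^{-N}).
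\label{eq:RY}
\end{equation}

We draw three conclusions from Lemma~\ref{lem:cross}. First, $\bR$ commutes up to $O(\theta)$ with
\[
\Delta=\Pi_1^a-\Pi_1^b+\Pi_1^{a'}-\Pi_1^{b'},
\]
and therefore with its spectral projections. Second, $\bR=\bR^0+O(\delta^{1/4})$, where $\bR^0$ commutes with all four labels. Third, $\bR^0=1$ in the sector $0000$, while $\bR^0=-\bF+O(h)$ in the sectors $1010$ and $0101$, where $\bF$ is the flip of the two probes. Since $K(u)\otimes K(u')$ has a component of norm at least $c$ in the sector $0000$, we also get $\tau=1+O(\delta^{1/4})$.

Now $\Pi^{1010}$ is the projection onto $\Delta=2$, and $\Pi^{1010}Y$ and $\Pi^{1010}\tilde Y$ are $O(\delta)$. So~\eqref{eq:RY} yields
\begin{equation}
\Pi^{1010}\tilde Y=\bR\,\Pi^{1010}Y+O(\delta^{5/4})=-\bF\,\Pi^{1010}Y+O(\delta^{5/4}).
\label{eq:anti}
\end{equation}
Let $Y_0$ be defined like $Y$, but with $u'=u$. By~\eqref{eq:small} and~\eqref{eq:close},
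\[
\Pi^{1010}Y=\Pi^{1010}Y_0+O(\delta^{5/4}),\qquad\Pi^{1010}\tilde Y=\bF\,\Pi^{1010}Y_0+O(\delta^{5/4}).
\]
Comparison with~\eqref{eq:anti} shows that $\|\Pi^{1010}Y_0\|\le C\delta^{5/4}$. Since $\Phi_j^{1*}(E_j)=Y_0^*\Pi^{1010}Y_0$, this proves Part (ii).

\subsubsection{Proof of Part (iii)}

For the first inequality we keep the preceding notation. Let $\Pi'$ be the projection $\Pi^{10}$ of the probe $(a',b')$, and let $E'=\cI_{u'}^*\Pi^{10}\cI_{u'}$. Then
\[
\Phi_j^*(E')=Y^*\Pi'Y,\qquad E'=\tilde Y^*\Pi'\tilde Y .
\]
Let $\Pi_\Delta$ be the projection onto $\Delta=1$. In the range of $\Pi'(1-\Pi_\Delta)$ both probes are broken, so $\Pi'(1-\Pi_\Delta)Y$ and $\Pi'(1-\Pi_\Delta)\tilde Y$ are $O(\delta)$. Moreover, $\Pi_\Delta Y=O(\sqrt\delta)$, $[\bR,\Pi_\Delta]=O(\theta)$ and $[\bR,\Pi']=O(\delta^{1/4})$. By~\eqref{eq:RY},
\[
\tau\,\Pi'\tilde Y=\Pi'\bR\,\Pi_\Delta Y+O(\delta)=\bR\,\Pi'Y+O(\delta^{3/4}).
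\]
Both $\Pi'\tilde Y$ and $\Pi'Y$ are $O(\sqrt\delta)$. Multiplying each side by its adjoint gives $\Phi_j^*(E')=E'+O(\delta^{5/4})$. Since $E'=E_j+O(\delta^{5/4})$ by~\eqref{eq:small} and~\eqref{eq:close}, the first inequality follows.

For the second inequality, let $Y$ now be the isometry obtained by sending the probes in the order $j+1,\dots,m,j$, and let $\tilde Y$ correspond to the order $j,j+1,\dots,m$. If $\Pi$ is the chosen projection of the probe $j$, then
\[
\Phi_{j+1}^*\circ\dots\circ\Phi_m^*(E_j)=Y^*\Pi Y,\qquad E_j=\tilde Y^*\Pi\tilde Y .
\]
Let $a,b$ be the two lines of the probe $j$. Let $\bR_a$ and $\bR_b$ be the products of the crossings $\sR$ that move $a$, and then $b$, past the $2(m-j)$ lines of the other probes, and put $\bR=\bR_b\bR_a$. By Lemma~\ref{lem:dark} and~\eqref{eq:RVV},
\[
\bR Y=\tau\tilde Y+O(m\e^{-N}),\qquad|\tau|=1 .
\]

We claim that $\bR_a$ and $\bR_b$ almost preserve the labels of $a$ and $b$, respectively. The arguments $w$ of the crossings are $\pm(u_j-u_k)$ and $\pm(u_j+u_k)$ with $k>j$. They satisfy $\theta^2\le|w|\le1$, because $m\theta^2\le\delta^{3/2}$. Each crossing obeys~\eqref{eq:VZV}, and by Lemmas~\ref{lem:cross} and~\ref{lem:flip}(i) its matrix $D$ has
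\[
\smin(D)\ge1-C(\theta^2+\theta^4/w^2).
\]
These matrices multiply. Since $|u_j-u_k|\ge c|j-k|/m$, the matrix $D$ of $\bR_a$, or of $\bR_b$, satisfies
\[
\smin(D)\ge1-C(m\theta^2+m^2\theta^4)\ge1-C\delta^{3/2}.
\]
Lemma~\ref{lem:flip}(ii) then gives $\nu(\bR_a)+\nu(\bR_b)\le C\delta^{3/4}$, as claimed.

It follows that $[\bR,\Pi]=O(\delta^{3/4})$, and so $\tau\,\Pi\tilde Y=\bR\,\Pi Y+O(\delta^{3/4})$. As $\Pi Y$ and $\Pi\tilde Y$ are $O(\sqrt\delta)$, we conclude that
\[
\|Y^*\Pi Y-\tilde Y^*\Pi\tilde Y\|\le C\delta^{5/4}.
\]
This is the second inequality of Part (iii), and the proof of Theorem~\ref{thm:probes} is complete.\qed

\end{document}
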